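\documentclass[10pt]{amsart}
\usepackage{amssymb,amsfonts,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sy}{\mathbb{S}^n}
\newcommand{\Dih}{\mathbb{D}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\trace}{trace}
\DeclareMathOperator{\dv}{div}

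\begin{document}
\title[Arbitrary dynamics in long-time asymptotics]{Arbitrary dynamics in the long-time asymptotics of fully nonlinear homogeneous parabolic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the equation
\[
u_t+F(D^2u)=0
\]
in $\R^n$, with $F$ uniformly elliptic and positively homogeneous, and with compactly supported initial data. Solutions of one sign are known to be asymptotically self-similar. We prove that, in every dimension $n\geq2$, the rescaled profiles of sign-changing solutions can follow any prescribed smooth vector field on any closed manifold, up to an arbitrarily small error in the Lipschitz norm. The operator can be a maximum of finitely many linear operators with constant coefficients, all close to the Laplacian. In the plane it can instead be isotropic. In particular, a single Bellman equation can have log-periodic and chaotic asymptotics, a whole interval of anomalous exponents, and solutions with no decay exponent. For $n\geq3$, self-similarity fails for an open set of operators and a set of data of codimension one.
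\end{abstract}

\maketitle

\section{Introduction and main results}

A scale-invariant diffusion equation is expected to forget the details of localized initial data, so that at large times its solutions resemble solutions which share the invariance. This is Barenblatt's principle of intermediate asymptotics \cite{Barenblatt}. In the language of the renormalization group \cite{BKL,GMOL}, the rescaled evolution should converge to a fixed point. For the heat equation the principle holds without exception. Set
\[
\Gamma(y):=e^{-|y|^2/4},\qquad E_k:=\operatorname{span}\{\partial^\beta\Gamma:|\beta|=k\}.
\]
A nonzero, compactly supported initial datum has a first nonvanishing moment. If its order is $k$, then $t^{(n+k)/2}u(t^{1/2}y,t)$ converges to a nonzero element of $E_k$.

\medskip

In this article we test the principle on the Cauchy problem
\begin{equation}\label{eq:PDE}
u_t+F(D^2u)=0\quad\mbox{in }\R^n\times(1,\infty),\qquad u(\cdot,1)=g\in C^\infty_c(\R^n),
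\end{equation}
where $F$ is uniformly elliptic and positively homogeneous of degree one. (Starting at $t=1$ simplifies the formulas.) The main examples are the \emph{Bellman operators}
\begin{equation}\label{eq:bellman}
F(M)=\max_{1\leq i\leq I}\,[-\trace(A_iM)],
\end{equation}
with $A_1,\dots,A_I$ constant and positive definite. They govern the optimal control of a martingale whose covariance is chosen from a finite list.

Armstrong and Trokhimtchouk \cite{AT} proved that every such $F$ has a positive and a negative self-similar solution $\Phi^\pm(x,t)=t^{-\alpha^\pm}\varphi^\pm(t^{-1/2}x)$. They also showed that every nonzero solution of one sign converges, after rescaling, to a multiple of $\Phi^+$ or $\Phi^-$. The \emph{anomalous exponents} $\alpha^\pm$ take the place of $n/2$, so this is the nonlinear form of the case $k=0$ above. One would expect the other values of $k$ to give further anomalous exponents and sign-changing self-similar solutions, which describe the remaining solutions of \eqref{eq:PDE}.

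Our main result shows that this is false for $n\geq2$, and that essentially any finite-dimensional dynamics can appear in place of a fixed point. We write $[G]$ for the Lipschitz constant of a function $G$ of symmetric matrices, so that $[F+\trace]$ measures the distance from \eqref{eq:PDE} to the heat equation. We say that $u$ is \emph{asymptotic to} $\Phi$, and write $u\sim\Phi$, if
\[
\|u(\cdot,t)-\Phi(\cdot,t)\|_\infty\leq Ct^{-1/8}\|\Phi(\cdot,t)\|_\infty\quad\mbox{for all large }t.
\]

\begin{thm}\label{thm:main}
Let $n\geq2$ and $\delta>0$. Let $\cM$ be a closed smooth manifold of any dimension, $X$ a smooth vector field on $\cM$, and $c\in C^\infty(\cM)$. Then there is a Bellman operator $F$ with $[F+\trace]<\delta$ for which the following holds. There are constants $\alpha,\omega>0$, a vector field $\tilde X$ and a function $\tilde c$ with
\[
\|\tilde X-X\|_{C^{0,1}(\cM)}+\|\tilde c-c\|_{C^{0,1}(\cM)}<\delta,
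\]
and a continuous family $\{\varphi_z\}_{z\in\cM}\subseteq C_0(\R^n)\setminus\{0\}$ with $z\mapsto\varphi_z/\|\varphi_z\|_\infty$ injective, such that for every orbit $z(\cdot)$ of $\tilde X$:
\begin{enumerate}
\item the function
\begin{equation}\label{eq:Phi}
\Phi(x,t):=t^{-\alpha}\exp\Big(\int_0^{\omega\log t}\tilde c(z(s))\,ds\Big)\,\varphi_{z(\omega\log t)}\big(t^{-1/2}x\big)
\end{equation}
solves $\Phi_t+F(D^2\Phi)=0$ in $\R^n\times(0,\infty)$;
\item there exists $g\in C_c^\infty(B_1)$ for which the solution of \eqref{eq:PDE} satisfies $u\sim\Phi$.
\end{enumerate}
If $n=2$, then in place of a Bellman operator we may take an operator which is smooth away from the origin and, as we prefer, either convex or a function of the eigenvalues of $D^2u$ alone.
\end{thm}

The dimension of $\cM$ is unrelated to $n$. In the isotropic case, the only freedom in the equation is one function of one variable.

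We call $\hat u(y,t):=u(t^{1/2}y,t)/\|u(\cdot,t)\|_\infty$ the \emph{profile} of $u$. Taking $X$ to be an Anosov vector field, we obtain the following.

\begin{cor}\label{cor:chaos}
For every $n\geq2$ there are a Bellman operator $F$, with $[F+\trace]$ as small as we like, and numbers $0<\alpha_1<\alpha_2$ with these properties.
\begin{enumerate}
\item Every closed subinterval of $[\alpha_1,\alpha_2]$, and every single point of it, is the set of limit points as $t\to\infty$ of $-\log\|u(\cdot,t)\|_\infty/\log t$, for some $g\in C_c^\infty(B_1)$.
\item There are infinitely many solutions $\Phi$ whose profiles are nonconstant periodic functions of $\log t$, with disjoint orbits. Each satisfies $u\sim\Phi$ for some $g\in C_c^\infty(B_1)$.
\item For some $g\in C^\infty_c(B_1)$, the limit points of $\hat u(\cdot,t)$ form a closed three-manifold, on which the evolution of profiles is orbit equivalent to an Anosov flow.
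\end{enumerate}
\end{cor}

The solutions we construct in the plane decay like a large power of $t$ and have many symmetries. Our second theorem shows that neither feature is needed if $n$ is large enough. Let $\Sigma(F)$ be the set of $g\in C_c^\infty(B_1)$ whose solution is asymptotic to no positive multiple of $\Phi^+$ or $\Phi^-$, with the $C^1$ topology. For the heat equation this is the hyperplane of data with zero mass. For nearby operators it is a graph over that hyperplane (Remark \ref{rem:zero}).

\begin{thm}\label{thm:stable}
Suppose that $n\geq3$ and that $\cM$ embeds in $\R^{n-1}$. Then the Bellman operator $F$ in Theorem \ref{thm:main} can be chosen so that the conclusions hold, with $\alpha=(n+1)/2$, for every positively homogeneous $F'$ with $[F'-F]$ small enough. Moreover, for all $g$ in a nonempty, relatively open subset of $\Sigma(F')$,
\[
\min_{z\in\cM}\big\|\hat u(\cdot,t)-\varphi_z/\|\varphi_z\|_\infty\big\|_\infty\to0\quad\mbox{as }t\to\infty.
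\]
\end{thm}

For instance, in three dimensions an open set of operators has a limit cycle of profiles which attracts an open subset of $\Sigma$.

Both theorems rest on a description of the solutions which decay no faster than a given power of $t$, for equations near the heat equation. The Hermite spaces $E_k$ survive the perturbation, but each of them acquires a flow.

\begin{thm}\label{thm:reduction}
For $n\geq1$ and an integer $K\geq0$ there is $\ep_0>0$ such that the following holds if $F$ is positively homogeneous and $[F+\trace]\leq\ep_0$. For each $0\leq k\leq K$ there are a vector field $\cV_k$ on $E_k$ and an injective map $p\mapsto U_p$ from $E_k$ to $C_0(\R^n)$, both Lipschitz and positively homogeneous, such that:
\begin{enumerate}
\item if $p(\cdot)$ is the orbit of $\cV_k$ with $p(0)=p$, then
\[
\Phi^p(x,t):=t^{-(n+k)/2}\,U_{p(\log t)}(t^{-1/2}x)
\]
is a solution in $\R^n\times(0,\infty)$;
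\item for every $p\in E_k\setminus\{0\}$ there exists $g\in C_c^\infty(B_1)$ with $u\sim\Phi^p$;
\item for every $g\in C_c^\infty(\R^n)$, either $\|u(\cdot,t)\|_\infty=O(t^{-(n+K)/2-1/4})$, or $u\sim\Phi^p$ for exactly one $k\leq K$ and one $p\in E_k\setminus\{0\}$.
\end{enumerate}
\end{thm}

If $k=0$ or $n=1$, then $E_k$ is a line and every $\Phi^p$ is self-similar. The same is true of radial $\Phi^p$ when $F$ is isotropic. The behavior in Theorem \ref{thm:main} is therefore absent from these settings.

\medskip

Anomalous exponents for \eqref{eq:PDE} were first studied for Barenblatt's equation of elasto-plastic filtration; see Kamin, Peletier and V\'azquez \cite{KPV}, Goldenfeld, Martin, Oono and Liu \cite{GMOL}, and Aronson and V\'azquez \cite{AV}. For general $F$, the solutions $\Phi^\pm$ were also constructed by Meneses and Quaas \cite{MQ}. Sign-changing self-similar solutions have been found by ODE methods, for example by Hulshof \cite{Hulshof} for the porous medium equation and by Caffarelli and Stefanelli \cite{CS} for Barenblatt's equation.

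Complicated long-time behavior is known to occur when it is built into the problem scale by scale. V\'azquez and Zuazua \cite{VZ} and Cazenave, Dickstein and Weissler \cite{CDW} encode it in the tail of the initial data. Carrillo and V\'azquez \cite{CV} encode it in a nonlinearity which is not scale invariant. Neither mechanism is available for \eqref{eq:PDE}. The possibility of periodic or chaotic renormalization flows is discussed by Morozov and Niemi \cite{MN} in field theory, and by Eggers and Fontelos \cite{EF} for singularities.

The closest antecedents of Theorem \ref{thm:main} are the realization theorems for semilinear equations in bounded domains due to Pol\'a\v cik \cite{P91,P92}, Prizzi and Rybakowski \cite{PR}, and Dancer and Pol\'a\v cik \cite{DP}. We take from them the strategy of prescribing a Taylor polynomial of a reduced vector field. In those works one may choose $x$-dependent coefficients or the domain. Here the domain is $\R^n$ and the nonlinearity sees only the direction of the Hessian. The use of invariant manifolds in similarity variables is due to Wayne \cite{Wayne}; see also Gallay and Wayne \cite{GW}.

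\medskip

The main difficulty is to show that the reduced vector field can be prescribed in a fixed dimension. For $F=-\trace-\ep G$, the field $\cV_k$ is close to $\ep V_G$, where $V_G(p)$ is the projection of $G(D^2p)$ onto $E_k$. We restrict $V_G$ to functions with a dihedral symmetry of large order. Its Taylor coefficients are linear functionals of $G$, and we must prove that they are independent. A value of $G$ is felt at many points of the plane at once, and we separate their contributions with the Lindemann--Weierstrass theorem. What is left is a local problem, which we solve using Siegel's theorem on Bessel functions and the singularity produced by a fold of the Hessian map.

\medskip

Section \ref{sec:notation} fixes notation. We prove Theorem \ref{thm:reduction} in Section \ref{sec:reduction}, study the fields $V_G$ in Section \ref{sec:realization}, and prove the remaining results in Section \ref{sec:dynamics}.

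\section{Notation and hypotheses}\label{sec:notation}

We write $\R_+=(0,\infty)$. The space $\Sy$ of real symmetric matrices carries the Frobenius norm $|M|$. Every operator $F$ or $G:\Sy\to\R$ below is Lipschitz and positively homogeneous of degree one. We call it \emph{smooth} if it is $C^\infty$ away from the origin. It is \emph{invariant} under a group of orthogonal matrices if $G(RMR^T)=G(M)$ for each $R$ in the group, and \emph{isotropic} if the group is $O(n)$. If $\ep:=[F+\trace]<1$, then $F$ is uniformly elliptic with constants $1-\ep$ and $1+\ep$. Solutions are viscosity solutions, and \emph{the} solution of \eqref{eq:PDE} is the unique one which is bounded on bounded time intervals.

Let $H:=L^2(\R^n;\Gamma^{-1}dy)$, with norm $\|\cdot\|$. The operator
\[
\mathcal L:=-\Delta-\tfrac12y\cdot D-\tfrac n2
\]
is self-adjoint in $H$ and equals $j/2$ on $E_j$, and $H$ is the orthogonal sum of the $E_j$. Denote the projections by $\Pi_j$, and let $H_m$ be the space with norm
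\[
\|v\|_m^2:=\sum_{j\geq0}(1+j)^m\|\Pi_jv\|^2.
\]
Each $\partial_i$ maps $E_j$ into $E_{j+1}$, and $\|Dv\|^2=\frac{n+j}2\|v\|^2$ on $E_j$. Hence
\begin{equation}\label{eq:hess}
\|D^2v\|\leq C\|v\|_2 .
\end{equation}
For an interval $I$ and a weight $\mu(s)$, define Hilbert spaces by the norms
\[
\|f\|_{\cY(I,\mu)}^2:=\int_I\mu^2\|f\|^2\,ds,\qquad
\|v\|_{\cX(I,\mu)}^2:=\int_I\mu^2\big(\|v\|_2^2+\|v_s\|^2\big)\,ds.
\]
Our weights are $1$, $e^{\pm s/4}$ and $e^{-|s|/4}$. For these, the usual trace inequality reads $\mu(s)\|v(s)\|_1\leq C\|v\|_{\cX(I,\mu)}$. Finally, an operator $G$ defines a vector field on each $E_k$ by
\begin{equation}\label{eq:VG}
V_G(p):=\Pi_k\,G(D^2p).
\end{equation}

\section{Reduction to finite dimensions}\label{sec:reduction}

In this section we prove Theorem \ref{thm:reduction}. Write $G:=-F-\trace$ and $\ep:=[G]$. We take $\ep$ small, depending on $n$ and $K$. The substitution
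\begin{equation}\label{eq:subst}
u(x,t)=t^{-(n+k)/2}\,v(t^{-1/2}x,\log t)
\end{equation}
turns the equation into
\begin{equation}\label{eq:level}
\cA_kv:=v_s+\big(\mathcal L-\tfrac k2\big)v=G(D^2v).
\end{equation}
We call this the equation \emph{at level $k$}. Multiplying $v$ by $e^{s/2}$ raises the level by one.

The moments of order at most $k$ of a function in $C_c^\infty(B_1)$ can be prescribed. We may therefore fix a subspace $\cZ_k\subseteq C_c^\infty(B_1)$ which $\Pi_0+\dots+\Pi_k$ maps isomorphically onto $E_0\oplus\dots\oplus E_k$. Set $\cZ_{-1}:=\{0\}$.

\begin{lem}\label{lem:linear}
The following maps are isomorphisms, for $k\geq0$ in \textup{(a)} and \textup{(b)} and for $k\geq-1$ in \textup{(c)}:
\begin{enumerate}
\item[(a)] $v\mapsto\big(\cA_kv,\int_0^1\Pi_kv\,ds\big)$, from $\cX(\R,e^{-|s|/4})$ to $\cY(\R,e^{-|s|/4})\times E_k$;
\item[(b)] $v\mapsto\cA_kv$, from $\cX(\R,e^{s/4})$ to $\cY(\R,e^{s/4})$;
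\item[(c)] $(v,\zeta)\mapsto(\cA_kv,v(0)-\zeta)$, from $\cX(\R_+,e^{s/4})\times\cZ_k$ to $\cY(\R_+,e^{s/4})\times H_1$.
\end{enumerate}
\end{lem}
\begin{proof}
The equation $\cA_kv=f$ splits into $v_j'+\frac{j-k}2v_j=f_j$, where $v_j=\Pi_jv$. For $j<k$ the weights force us to integrate from $+\infty$. For $j>k$ we must integrate from $-\infty$ in (a) and (b), and we integrate from $0$ in (c). The kernel, multiplied by $e^{|s|/4}$, has $L^1$ norm at most $4/|j-k|$. Young's inequality then gives the required bounds.

For $j=k$ we integrate from $+\infty$ in (b) and (c). In (a) we integrate from $0$ and add the constant determined by $\int_0^1v_k$. Young's inequality applies again, with kernel $e^{-|s|/4}$.

In (c), the values $v_j(0)$ for $j\leq k$ are now known. They determine $\zeta$, and hence $v_j(0)$ for $j>k$. The term $e^{-(j-k)s/2}v_j(0)$ adds at most $C(1+j)\|v_j(0)\|^2$ to $\|v\|^2_{\cX}$.
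\end{proof}

By \eqref{eq:hess}, for any fixed $v^0$ the map $v\mapsto G(D^2v^0+D^2v)-G(D^2v^0)$ is $C\ep$-Lipschitz from $\cX(I,\mu)$ to $\cY(I,\mu)$. If we subtract it from $\cA_k$, the maps in Lemma \ref{lem:linear} therefore remain bi-Lipschitz bijections. We refer to these as the \emph{nonlinear forms} of (a), (b) and (c). The next lemma returns us from these spaces to viscosity solutions.

\begin{lem}\label{lem:reg}
Let $v,\bar v\in\cX(I,1)$ solve \eqref{eq:level} on $I=(s-1,s+1)$. Then the corresponding functions $u,\bar u$ are continuous viscosity solutions, and
\begin{equation}\label{eq:sup}
|v(y,s)-\bar v(y,s)|\leq Ce^{-|y|^2/C}\|v-\bar v\|_{\cX(I,1)}.
\end{equation}
If $v\in\cX((0,T),1)$ solves \eqref{eq:level} for every $T$, and $v(0)=g\in C^\infty_c(\R^n)$, then $u$ is the solution of \eqref{eq:PDE}.
\end{lem}
\begin{proof}
We may assume $s=0$. The function $h:=u-\bar u$ belongs to $W^{2,1}_{2,\mathrm{loc}}$ and satisfies $|h_t-\Delta h|\leq\ep|D^2h|$. Thus $h_t=\trace(AD^2h)$ for a measurable $A$ with $|A-\mathrm{Id}|\leq\ep$. By the Calder\'on--Zygmund estimate, if $\ep$ is small then one Neumann series inverts this linear operator, with zero initial values, in all the spaces $L^q$ with $2\leq q\leq n+3$. Cutting off and using the parabolic Sobolev inequality finitely many times, we bound the $W^{2,1}_{n+3}$ norm of $h$ on a cylinder by its $W^{2,1}_2$ norm on a larger one. This gives continuity and \eqref{eq:sup}. Taking $\bar v=0$, we see that $u$ is a $W^{2,1}_{n+3}$ strong solution, and hence a viscosity solution \cite{CKS}.

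For the last statement, apply the same argument to $u-g$, extended by zero for $t<1$. It solves a linear equation of the same kind with a bounded right side. So $u$ is bounded and continuous up to $t=1$.
\end{proof}

\begin{prop}\label{prop:eternal}
For each $p\in E_k$, equation \eqref{eq:level} has a unique solution $v^p\in\cX(\R,e^{-|s|/4})$ with $\int_0^1\Pi_kv^p\,ds=p$. In the norm of this space,
\begin{equation}\label{eq:close}
\|v^p-v^q-(p-q)\|_{\cX}\leq C\ep\|p-q\|.
\end{equation}
Define
\[
U_p:=v^p(0),\qquad\cV_k(p):=\int_0^1\Pi_kG(D^2v^p)\,ds.
\]
Then both maps are positively homogeneous, $\cV_k$ is $C\ep$-Lipschitz,
\begin{equation}\label{eq:bilip}
C^{-1}\|p-q\|\leq\|U_p-U_q\|_\infty\leq C\|p-q\|,
\end{equation}
and $v^p(s)=U_{p(s)}$, where $p(\cdot)$ is the orbit of $\cV_k$ through $p$.
\end{prop}
\begin{proof}
The nonlinear form of Lemma \ref{lem:linear}(a) gives existence, uniqueness and Lipschitz dependence on $p$. Applying (a) to $v^p-v^q-(p-q)$ gives \eqref{eq:close}. Homogeneity follows from uniqueness, and the bound on $\cV_k$ from \eqref{eq:hess}.

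The upper bound in \eqref{eq:bilip} follows from \eqref{eq:sup}. For the lower bound, \eqref{eq:close} and the trace inequality give $\|U_p-U_q-(p-q)\|_{L^2(B_1)}\leq C\ep\|p-q\|$, and $\|\cdot\|_{L^2(B_1)}$ is a norm on $E_k$.

Put $p(s):=\int_s^{s+1}\Pi_kv^p$. By uniqueness, $v^p(\cdot+s)=v^{p(s)}$. Therefore $v^p(s)=U_{p(s)}$, and
\[
p'(s)=\Pi_kv^p(s+1)-\Pi_kv^p(s)=\int_s^{s+1}\Pi_kG(D^2v^p)=\cV_k(p(s)).\qedhere
\]
\end{proof}

\begin{lem}\label{lem:complete}
If $v\in\cX(\R_+,e^{-s/4})$ solves \eqref{eq:level}, then $v-v^p\in\cX(\R_+,e^{s/4})$ for some $p\in E_k$. Both $p$ and $v-v^p$ depend continuously on $v$.
\end{lem}
\begin{proof}
Let $\chi(s)\geq0$ be smooth, equal to $0$ for $s\leq0$ and to $1$ for $s\geq1$. By the nonlinear form of Lemma \ref{lem:linear}(b), there is a unique $h\in\cX(\R,e^{s/4})$ with
\[
\cA_kh-\big(G(\chi D^2v+D^2h)-G(\chi D^2v)\big)=-\chi'v.
\]
Since $G(\chi D^2v)=\chi G(D^2v)$, the function $\chi v+h$ solves \eqref{eq:level} on $\R$. It lies in $\cX(\R,e^{-|s|/4})$, so it equals some $v^p$, and $v-v^p=(1-\chi)v-h$ on $\R_+$. For fixed $h$, the term in parentheses is bounded by $\ep|D^2h|$. By dominated convergence it depends continuously on $v$ in $\cY(\R,e^{s/4})$. Hence $h$ and $p$ depend continuously on $v$.
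\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reduction}]
Statement (1) follows from Proposition \ref{prop:eternal} and Lemma \ref{lem:reg}. By \eqref{eq:bilip} and Gronwall's inequality, for $s\geq0$,
\begin{equation}\label{eq:growth}
C^{-1}e^{-C\ep s}\|p-q\|\leq\|v^p(s)-v^q(s)\|_\infty\leq Ce^{C\ep s}\|p-q\|.
\end{equation}
Take $q=0$ and compare with \eqref{eq:sup}. We see that $u\sim\Phi^p$ whenever $p\neq0$ and $v-v^p\in\cX(\R_+,e^{s/4})$.

Let $p\in E_k$ and $g_0\in C_c^\infty(B_1)$. By the nonlinear form of Lemma \ref{lem:linear}(c), there is a unique pair $(h,\zeta)\in\cX(\R_+,e^{s/4})\times\cZ_k$ with
\begin{equation}\label{eq:shoot}
\cA_kh=G(D^2v^p+D^2h)-G(D^2v^p),\qquad h(0)-\zeta=g_0-U_p.
\end{equation}
Then $v^p+h$ solves \eqref{eq:level} with initial value $g_0+\zeta\in C_c^\infty(B_1)$. This proves (2).

Now let $g\in C_c^\infty(\R^n)$. The nonlinear form of (c) with $k=-1$ shows that the solution at level $0$ lies in $\cX(\R_+,e^{-s/4})$. Lemma \ref{lem:complete} provides $p\in E_0$. If $p\neq0$, then $u\sim\Phi^p$. If $p=0$, then the solution at level $1$ lies in $\cX(\R_+,e^{-s/4})$, and we repeat the argument. If $p=0$ at all levels up to $K$, then \eqref{eq:sup} gives the first alternative of (3). The uniqueness of $k$ and $p$ follows from \eqref{eq:growth}, since $\ep$ is small.
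\end{proof}

\begin{remark}\label{rem:zero}
By \cite{AT}, a nonzero solution with $g\geq0$ has $\|u(\cdot,t)\|_\infty$ comparable to $t^{-\alpha^+}$ and converges after rescaling to a multiple of $\Phi^+$, and $|\alpha^+-n/2|\leq C\ep$. The same holds for $g\leq0$ and $\Phi^-$. Thus the two rays of $E_0$ correspond to the positive multiples of $\Phi^+$ and $\Phi^-$, and $\Sigma(F)$ is the set of data with $p=0$ at level $0$. By the unique solvability of \eqref{eq:shoot} with $k=0$ and $p=0$, each line $g_0+\cZ_0$ meets $\Sigma(F)$ exactly once. The proof above and Lemma \ref{lem:complete} also show that the map taking $g\in\Sigma(F)$ to its parameter $p\in E_1$ is continuous and onto.
\end{remark}

We finish the section by identifying $\cV_k$ to first order.

\begin{lem}\label{lem:first}
Fix $k$ and a smooth operator $G$. Let $\cV_k$ be the vector field of $F=-\trace-\ep G'$. Then the Lipschitz constant of $\ep^{-1}\cV_k-V_G$ on $E_k$ tends to zero as $\ep+[G'-G]\to0$.
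\end{lem}
\begin{proof}
Up to a map with Lipschitz constant $C[G'-G]$, the difference is
\[
\mathcal E(p):=\int_0^1\Pi_k\big(G(D^2v^p)-G(D^2p)\big)\,ds.
\]
Suppose the claim fails along a sequence of operators. Since $\mathcal E$ is homogeneous, we find points $p_j\neq q_j$, both tending to a unit vector $p$, such that $\|\mathcal E(p_j)-\mathcal E(q_j)\|/\|p_j-q_j\|$ stays away from zero. We may assume that $e_j:=(p_j-q_j)/\|p_j-q_j\|$ converges.

Let $a_j(y,s)$ be the average of $DG$ over the segment from $D^2v^{q_j}$ to $D^2v^{p_j}$, with the convention $DG(0):=0$. Let $b_j(y)$ be its average from $D^2q_j$ to $D^2p_j$. By \eqref{eq:close}, the quotient above is at most
\[
C\ep+\big\|\,|a_j-b_j|\,|D^2e_j|\,\big\|_{\cY((0,1),1)}.
\]
Along a subsequence, $D^2v^{p_j}$ and $D^2v^{q_j}$ converge almost everywhere to $D^2p$. This is nonzero almost everywhere, since $p$ is analytic. Thus $a_j-b_j\to0$ boundedly and almost everywhere, and dominated convergence gives a contradiction.
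\end{proof}

\section{Realization of vector fields}\label{sec:realization}

We now show that the fields $V_G$ are essentially arbitrary. Suppose $E\subseteq E_k$ is invariant under $V_G$ and has a basis $\psi_0,\dots,\psi_N$. The \emph{coordinates} of $V_G$ are the functions $V^0,\dots,V^N$ of $\xi\in\R^N$ defined by
\[
V_G(p_\xi)=\sum_{i=0}^NV^i(\xi)\psi_i,\qquad p_\xi:=\psi_0+\xi_1\psi_1+\dots+\xi_N\psi_N.
\]
Until Proposition \ref{prop:dipole} we work in the plane. We fix $N,d\geq1$ and aim to prescribe the Taylor polynomials of order $d$ of the $V^i$ at $\xi=0$.

We treat two cases together. Case A will lead to convex operators, and Case B to isotropic ones. A pair $(k,\ell)$ of positive integers is \emph{admissible} if $q_N\ell\leq k<q_{N+1}\ell$, where
\begin{align*}
&\mbox{Case A:}\quad q_j:=2j+1,&&\ell\equiv3\mbox{ and }k\equiv9\pmod{12};\\
&\mbox{Case B:}\quad q_j:=j,&&k\mbox{ and }\ell\mbox{ are even, and }\ell\geq4.
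\end{align*}
Let $\theta$ be the polar angle and $\Dih_\ell$ the group generated by $\theta\mapsto-\theta$ and $\theta\mapsto\theta+2\pi/\ell$. Let $E$ be the space of $\Dih_\ell$-invariant elements of $E_k$. Set
\[
\kappa:=1/k,\qquad r:=(k/2)^{1/2}|y|,\qquad\rho:=\log r,\qquad\phi:=\ell\theta,\qquad m_j:=q_j\ell.
\]
Then $\Gamma=e^{-\kappa r^2/2}$. Separation of variables shows that $E$ has the orthogonal basis
\[
\psi_j=\Gamma f_j(r)\cos q_j\phi,\qquad0\leq j\leq N,
\]
where $f_j$ and $h_j:=\Gamma^{-1}\partial_\rho(\Gamma f_j)$ satisfy
\begin{equation}\label{eq:ode}
\partial_\rho f_j=h_j+\kappa r^2f_j,\qquad\partial_\rho h_j=\big(m_j^2-(1+2\kappa)r^2\big)f_j.
\end{equation}
Explicitly, $f_j=r^{m_j}\hat f_j$ and $h_j=r^{m_j}\hat h_j$, with
\begin{equation}\label{eq:series}
\hat f_j=\sum_{\nu\geq0}a_\nu r^{2\nu},\qquad a_0=1,\qquad a_\nu=\frac{\kappa(m_j+2\nu-2)-1}{4\nu(\nu+m_j)}\,a_{\nu-1}.
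\end{equation}
For admissible pairs, $\hat f_j$ is a multiple of the Laguerre polynomial $L^{(m_j)}_{(k-m_j)/2}(\kappa r^2/2)$, and $f_j$ has degree $k$. The series $\hat f_j$ and $\hat h_j$ also make sense for all real $\kappa$ and $\ell>0$, and their coefficients are rational functions of $(\kappa,\ell)$.

We use operators of the form
\begin{equation}\label{eq:G}
G(M)=(\trace M)\,\gamma(w(M)),\qquad w(M):=\frac{M_{11}-M_{22}+2\ii M_{12}}{\trace M},
\end{equation}
with $\gamma\in C_c^\infty(\mathbb C;\R)$, and $G(M)=0$ if $\trace M=0$. These are smooth. In Case A we require $\gamma$ to be invariant under $w\mapsto\bar w$ and $w\mapsto e^{2\pi\ii/\ell}w$, so that $G$ is $\Dih_\ell$-invariant. In Case B we require $\gamma$ to be radial, so that $G$ is isotropic. In both cases $V_G$ maps $E$ to itself.

Define
\[
T_j:=-r^2\big((1+2\kappa)f_j+\kappa h_j\big),\quad A_j:=2m_j^2f_j-2h_j+T_j,\quad B_j:=2m_j(f_j-h_j),
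\]
and, with $\xi_0:=1$,
\[
\tau_\xi:=\sum_{j=0}^N\xi_jT_j\cos q_j\phi,\qquad\sigma_\xi:=\sum_{j=0}^N\xi_j\big(A_j\cos q_j\phi+\ii B_j\sin q_j\phi\big).
\]
Writing the Hessian in polar coordinates and using \eqref{eq:ode}, we find
\[
\Delta p_\xi=\tfrac k2r^{-2}\Gamma\tau_\xi,\qquad W_\xi:=w(D^2p_\xi)=e^{2\ii\theta}\sigma_\xi/\tau_\xi.
\]
Hence, for constants $C_i>0$,
\begin{equation}\label{eq:Vi}
V^i(\xi)=C_i\iint\Gamma f_i\cos(q_i\phi)\,\tau_\xi\,\gamma(W_\xi)\,d\rho\,d\theta.
\end{equation}

We will differentiate \eqref{eq:Vi} at $\xi=0$, take $W_0$ as the variable of integration, and integrate by parts. Let us first record the result of this formal calculation. Put
\[
Z^1_\xi:=\log|\sigma_\xi/\tau_\xi|,\qquad Z^2_\xi:=2\phi/\ell+\arg(\sigma_\xi/\tau_\xi).
\]
Let $Z:=(Z^1,Z^2)$ in Case A and $Z:=Z^1$ in Case B. Regarding $\gamma$ locally as a function of $Z$, define $c_{\beta,a}$ by the chain rule:
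\[
\partial_\xi^\beta\big(\tau_\xi\gamma(Z_\xi)\big)\big|_{\xi=0}=\sum_{|a|\leq|\beta|}c_{\beta,a}\,(\partial^a\gamma)(Z_0).
\]
In Case A, the Jacobian of $Z_0$ and the derivatives with respect to $Z^1_0$ and $Z^2_0$ are
\begin{gather*}
\cJ:=\partial_\rho Z_0^1\,\partial_\phi Z_0^2-\partial_\phi Z_0^1\,\partial_\rho Z_0^2,\\
\cD_1:=\cJ^{-1}\big(\partial_\phi Z_0^2\,\partial_\rho-\partial_\rho Z_0^2\,\partial_\phi\big),\qquad
\cD_2:=\cJ^{-1}\big(\partial_\rho Z_0^1\,\partial_\phi-\partial_\phi Z_0^1\,\partial_\rho\big).
\end{gather*}
In Case B, $Z_0$ depends only on $r$, and we set $\cJ:=\partial_\rho Z_0^1$ and $\cD_1:=\cJ^{-1}\partial_\rho$. Integration by parts produces the densities
\begin{equation}\label{eq:R}
R_{i,\beta}:=\Gamma^{-1}\sum_{|a|\leq|\beta|}(-\cD)^a\big(\Gamma f_i\cos(q_i\phi)\,c_{\beta,a}\,\cJ^{-1}\big).
\end{equation}
In Case B the right side is a trigonometric polynomial in $\phi$, and $R_{i,\beta}$ will denote its mean.

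In Case A, let $\cI$ be the set of all pairs $(i,\beta)$ with $0\leq i\leq N$ and $|\beta|\leq d$. In Case B, keep only those for which $i$ is a sum, with suitable signs, of $\beta_j$ copies of each $j$. For the pairs we keep, $\cos(i\phi)\prod_j\cos^{\beta_j}(j\phi)$ has positive mean. For the others, no constant Fourier mode can occur in \eqref{eq:R}, and $R_{i,\beta}=0$.

We need two classical results. Both are in Shidlovskii's book \cite{Shidlovskii}. The second is a special case of a theorem of Siegel \cite{Siegel}; see also Kolchin \cite{Kolchin}.

\begin{thm}[Lindemann--Weierstrass]\label{thm:LW}
The exponentials of distinct algebraic numbers are linearly independent over the algebraic numbers.
\end{thm}

\begin{thm}[Siegel]\label{thm:siegel}
Let $\nu_0,\dots,\nu_N$ be distinct rational numbers in $[0,\frac12)$, and let $J_\nu$ be the Bessel function. The functions $r^{-\nu_j}J_{\nu_j}(r)$ and their first derivatives are algebraically independent over $\mathbb C(r)$.
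\end{thm}

\begin{lem}\label{lem:indep}
There is an admissible pair for which $\cJ\not\equiv0$ and the functions $R_{i,\beta}$, $(i,\beta)\in\cI$, are linearly independent.
\end{lem}
\begin{proof}
\emph{Step 1.} Treat $\kappa,\ell,r,f_j,h_j$ as independent variables, with $\partial_\rho$ acting by \eqref{eq:ode} and by $\partial_\rho r=r$, $\partial_\rho\Gamma=-\kappa r^2\Gamma$. Then
\[
R_{i,\beta}=P_{i,\beta}/Q,
\]
where $P_{i,\beta}$ and $Q$ are polynomials in these variables and in $\cos\phi$, $\sin\phi$, with rational coefficients. The common denominator $Q$ is a product of powers of $\ell$, $\tau_0$, $|\sigma_0|^2$ and the numerator of $\cJ$. Since \eqref{eq:ode} is linear, each of these polynomials is homogeneous in each pair $(f_j,h_j)$ separately.

We claim that the $P_{i,\beta}$ are linearly independent polynomials when
\[
\kappa=0,\qquad\ell=\ell_*:=1/(4N+4).
\]
Write $m:=m_0$, which is $\ell_*$ in Case A and $0$ in Case B. Put $\eta:=h_0/f_0$, so that $\partial_\rho\eta=m^2-r^2-\eta^2$. On the axis $\phi=0$ the ratio $\sigma_0/\tau_0$ equals
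\[
\chi:=\frac{A_0}{T_0}=1-\frac{2(m^2-\eta)}{r^2},\qquad\mbox{and}\qquad\partial_\rho\chi=\frac{2\big(3m^2+1-r^2-(\eta+1)^2\big)}{r^2}.
\]
Consider the point $\mathfrak p$ given by
\[
\phi=0,\qquad r^2=3m^2+1,\qquad f_0=1,\qquad h_0=-1,
\]
leaving $f_j,h_j$ free for $j\geq1$. At $\mathfrak p$ we have
\[
\tau_0=-r^2\neq0,\qquad\chi=(m^2-1)/r^2\neq0,\qquad\partial_\rho\chi=0,\qquad\partial_\rho^2\chi=-4.
\]
Thus $\partial_\rho Z^1_0=0\neq\partial_\rho^2Z_0^1$ at $\mathfrak p$. In Case A we also have $\partial_\phi Z_0^1=\partial_\rho Z_0^2=0$ on the whole axis, and at $\mathfrak p$
\[
\partial_\phi Z_0^2=\frac2\ell+\frac{B_0}{A_0}=\frac2\ell+\frac{4\ell}{1-\ell^2}\neq0.
\]
It follows that $Z_0$ has a fold:
\begin{equation}\label{eq:fold}
\cJ=0,\qquad\cJ\cD_1\cJ\neq0,\qquad\cJ\cD_2\cJ=0\qquad\mbox{at }\mathfrak p,
\end{equation}
the last relation being present only in Case A. In particular $Q\neq0$.

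The vector fields $\cJ\cD_l$ are regular at $\mathfrak p$, and for any $S$ regular at $\mathfrak p$,
\[
\cD_l\big(S\cJ^{-\nu}\big)=\cJ^{-\nu-2}\big(\cJ\cdot\cJ\cD_lS-\nu S\cdot\cJ\cD_l\cJ\big).
\]
Therefore $\cJ^{2b+1}R_{i,\beta}$ is regular at $\mathfrak p$ if $|\beta|\leq b$, and vanishes there if $|\beta|<b$. If $|\beta|=b$, then by \eqref{eq:fold} only the term $\cD_1^b$ of \eqref{eq:R} contributes to its value. The coefficient $c_{\beta,a}$ of that term is $\tau_0\prod_j(\partial_{\xi_j}Z^1)^{\beta_j}$. So the value is a nonzero constant times
\begin{equation}\label{eq:monomial}
f_i\prod_{j=1}^N\lambda_j^{\beta_j},\qquad\mbox{where }\lambda_j:=\frac{A_j}{A_0}-\frac{T_j}{T_0}.
\end{equation}
In Case B the constant includes the positive mean noted above.

Now $\lambda_j$ is a linear form in $(f_j,h_j)$ in which $h_j$ has coefficient $-2/A_0\neq0$. Hence $f_1,\lambda_1,\dots,f_N,\lambda_N$ are independent variables, and the expressions \eqref{eq:monomial} are distinct monomials in them. Given a nontrivial relation among the $R_{i,\beta}$, let $b$ be the largest $|\beta|$ which occurs. Multiplying by $\cJ^{2b+1}$ and evaluating at $\mathfrak p$, we reach a contradiction. This proves the claim.

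\emph{Step 2.} Let $\hat P_{i,\beta}$ and $\hat Q$ be obtained by substituting $\hat f_j,\hat h_j$ for $f_j,h_j$. They are power series in $r$ whose coefficients are trigonometric polynomials in $\phi$. These depend rationally on $(\kappa,\ell)$, with no poles for $\ell>0$.

At $(0,\ell_*)$ the numbers $m_j$ are distinct rationals in $[0,\frac12)$. By \eqref{eq:series}, $\hat f_j$ is then a multiple of $r^{-m_j}J_{m_j}(r)$, and $\hat h_j=m_j\hat f_j+r\hat f_j'$. By Step 1 and Theorem \ref{thm:siegel}, the series $\hat P_{i,\beta}$ are linearly independent at $(0,\ell_*)$, and $\hat Q\neq0$. Both facts remain true modulo $r^L$ for some $L$. Modulo $r^L$, they are ensured by the nonvanishing of one minor and one coefficient. They therefore hold for all $(\kappa,\ell)$ with $\ell>0$ outside the zero set of a nonzero polynomial.

The number of admissible $k$ tends to infinity with $\ell$ in its residue class. So this polynomial is nonzero at $(1/k,\ell)$ for some admissible pair with $\ell\geq L$. Fix such a pair. By homogeneity, the actual function $P_{i,\beta}$ equals $r^{\ell e(i,\beta)}\hat P_{i,\beta}$ for an integer $e(i,\beta)$, and similarly for $Q$. In particular $\cJ\not\equiv0$. Given a nontrivial relation among the $P_{i,\beta}$, divide by $r^{\ell e}$, where $e$ is the least of the integers $e(i,\beta)$ which occur. We obtain a nontrivial relation among the $\hat P_{i,\beta}$ modulo $r^\ell$, which is impossible.
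\end{proof}

We fix the pair given by Lemma \ref{lem:indep} and justify the formal calculation. The congruences in Case A are used here.

\begin{lem}\label{lem:sheets}
There are a nonempty open set $\cO$ of values of $Z$ and analytic local inverses $y_1,\dots,y_S$ of $Z_0$ on $\cO$, with $S\geq1$ and with radii $r_1<\dots<r_S$, such that the following holds. For every $\gamma\in C^\infty_c(\cO)$, extended by symmetry, the functions $V^i$ are smooth near $\xi=0$, and
\begin{equation}\label{eq:jets}
\partial^\beta V^i(0)=C_i'\int_{\cO}\gamma\,\sum_{\nu=1}^S\pm\big(\Gamma R_{i,\beta}\big)\circ y_\nu\,dZ.
\end{equation}
Here $C_i'>0$, and the signs depend only on $\nu$.
\end{lem}
\begin{proof}
The polynomials $A_j$ and $T_j$ have degree $k+4$, with the leading term of $\kappa^2r^4f_j$. The polynomials $A_j,B_j,T_j$ are $O(r^{m_j})$ at $r=0$. Also, $A_0$ and $T_0$ have no common positive zero. Indeed, at such a point $h_0=m_0^2f_0$ and $(1+2\kappa+\kappa m_0^2)f_0=0$. Then $f_0=h_0=0$, contrary to uniqueness for \eqref{eq:ode}.

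\emph{Case A.} Here $m_0=\ell$. Near $r=0$ we have $A_0=2\ell(\ell-1)r^\ell+O(r^{\ell+2})$. The leading coefficient of $A_0$ has the sign $(-1)^{(k-\ell)/2}=-1$. Thus $A_0$ has a positive zero.

We claim that $B_0\neq0$ at every positive zero of $A_0$. At a common zero we would have $h_0=f_0\neq0$, and so $(1+3\kappa)r^2=2(\ell^2-1)$. That is,
\[
\varsigma:=\frac{\kappa r^2}2=\frac{\ell^2-1}{k+3}.
\]
This is not an integer, since $3$ divides $k$ and $\ell$. On the other hand, $f_0$ is a multiple of $r^\ell\Lambda(\varsigma)$, where $\Lambda$ is the monic Laguerre polynomial, which has integer coefficients. The equation $h_0=f_0$ reads
\[
\big(\varsigma-\tfrac{\ell-1}2\big)\Lambda(\varsigma)-\varsigma\Lambda'(\varsigma)=0.
\]
The left side is monic with integer coefficients, so its rational roots are integers. The claim follows.

Let $\mathcal N\subseteq\R_+$ be a compact neighborhood of the positive zeros of $A_0$ on which $T_0B_0\neq0$. Set
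\[
\cK:=\{r\in\mathcal N,\ |\cos\phi|\geq\tfrac12\}.
\]
For $r\notin\mathcal N$ we have $|A_j|+|T_j|\leq C|A_0|$. Since $q_j$ is odd, $|\cos q_j\phi|\leq q_j|\cos\phi|$. So for small $\xi$ and $r\notin\mathcal N$,
\[
|\operatorname{Re}\sigma_\xi|\geq\tfrac12|A_0\cos\phi|\geq C^{-1}|\tau_\xi|.
\]
For $r\in\mathcal N$ and $|\cos\phi|\leq\frac12$, the function $|\operatorname{Im}\sigma_\xi|$ is bounded below. Hence there is $\delta_0>0$ such that $|\sigma_\xi|\geq\delta_0|\tau_\xi|$ outside $\cK$ for all small $\xi$. If $\gamma$ is supported in $\{|w|<\delta_0\}$, the integrand of \eqref{eq:Vi} is thus supported in the compact set $\cK$, on which $\tau_0\neq0$. So $V^i$ is smooth near $0$, and we may differentiate under the integral.

The analytic map $W_0$ vanishes at an interior point of $\cK$, and its Jacobian is nonzero on a dense set. By Sard's theorem it attains a regular value $w_0$ with $0<|w_0|<\delta_0$ which is fixed by no nontrivial symmetry of the $w$-plane used in \eqref{eq:G}. By compactness, a small disc about $w_0$ is covered by finitely many analytic sheets. Let $\cO$ be this disc, in the coordinates $Z$.

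On $\cK$ we have
\[
|W_0|^2=\big(A_0^2+B_0^2\tan^2\phi\big)/T_0^2.
\]
Two preimages of $w_0$ with the same radius therefore have the same $\tan^2\phi$, and differ by an element of $\Dih_{2\ell}$. This group acts on $W_\xi$ through the symmetries of the $w$-plane, with kernel $\{y\mapsto\pm y\}$. So the two points are equal or opposite. After shrinking $\cO$, the sheets are $\pm y_1,\dots,\pm y_S$, with $r_1<\dots<r_S$. The integrand of \eqref{eq:Vi} is $\Dih_{2\ell}$-invariant. Changing variables on each sheet and integrating by parts, we obtain \eqref{eq:jets}, in which the signs are those of $\cJ$.

\emph{Case B.} Near $r=0$ we have $T_0=-(1+2\kappa)r^2+O(r^4)$ and $A_0=O(r^4)$, and $m_j\geq4$ for $j\geq1$. So for small $\xi$ we have $|W_\xi|\leq Cr^2$ near the origin, while $|W_\xi|\geq\frac34$ near infinity. Suppose $\gamma$ is supported in $\{\frac14<|w|<\frac12\}$. Since $A_0$ and $T_0$ have no common zero, the integrand of \eqref{eq:Vi} is supported, for small $\xi$, in a fixed compact subset of $\{r>0,\ A_0T_0\neq0\}$. The function $|A_0/T_0|$ takes all values in $(\frac14,\frac12)$. We let $\cO$ be a small interval about the logarithm of a regular one, and take for $y_\nu$ the finitely many inverse branches in the variable $r$. Then \eqref{eq:jets} follows as before.
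\end{proof}

\begin{lem}\label{lem:onto}
The linear map $\gamma\mapsto\big(\partial^\beta V^i(0)\big)_{(i,\beta)\in\cI}$ takes $C_c^\infty(\cO)$ onto $\R^{\cI}$.
\end{lem}
\begin{proof}
We must show that the sums in \eqref{eq:jets} are linearly independent functions on $\cO$. Let $D:=|\cI|$. By Lemma \ref{lem:indep} and analytic continuation, the functions $R_{i,\beta}\circ y_1$ are independent. So there are points $z_1,\dots,z_D\in\cO$ with
\begin{equation}\label{eq:det}
\det\big(R_{i,\beta}(y_1(z_b))\big)_{b,(i,\beta)}\neq0.
\end{equation}
By density we may assume that the corresponding values of $w$ (of $|w|$, in Case B) have rational coordinates. In the variables $(r\cos\theta,r\sin\theta)$, the map $W_0$ is rational with rational coefficients. Each $y_\nu(z_b)$ is a nondegenerate solution of a polynomial system over $\mathbb Q$, so its coordinates in these variables are algebraic (in Case B, its radius is). Hence the numbers $r_\nu(z_b)$ and $R_{i,\beta}(y_\nu(z_b))$ are algebraic.

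Form the determinant of the full sums in \eqref{eq:jets} at $z_1,\dots,z_D$, and expand it by linearity in each row. The result is
\[
\sum_{\nu_1,\dots,\nu_D}\pm\exp\Big(-\frac\kappa2\sum_{b=1}^Dr_{\nu_b}(z_b)^2\Big)\det\big(R_{i,\beta}(y_{\nu_b}(z_b))\big).
\]
The exponent for $\nu_1=\dots=\nu_D=1$ is strictly larger than all the others, and its coefficient is nonzero by \eqref{eq:det}. By Theorem \ref{thm:LW}, the sum is not zero.
\end{proof}

\begin{prop}\label{prop:plane}
Let $n=2$, let $\cB\subseteq\R_+^N$ be a closed ball, $\cW:\cB\to\R^{N+1}$ a smooth map, and $\delta>0$. There are $k$, $\ell$, a basis of the space $E$ of $\Dih_\ell$-invariant elements of $E_k$, and a smooth $\Dih_\ell$-invariant operator $G$, such that the coordinates of $V_G$ are within $\delta$ of $\cW$ in $C^1(\cB)$. We may arrange either that $k$ is odd or that $G$ is isotropic.
\end{prop}
\begin{proof}
On $\cB$ the squares $\xi_j^2$ are smooth coordinates. By approximation we may assume that $\cW^0$ and the quotients $\cW^j/\xi_j$ are polynomials in $\xi_1^2,\dots,\xi_N^2$. Choose $d$ larger than the degree of $\cW$, and apply the lemmas above in Case A or Case B. Each monomial $\xi^\beta$ of $\cW^i$ has $(i,\beta)\in\cI$, and the Taylor coefficients of order at most $d$ which are not indexed by $\cI$ vanish by \eqref{eq:jets}. So for $0<\eta<1$, Lemma \ref{lem:onto} gives an operator $G_\eta$ with
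\[
V^0(\xi)=\eta^{d-1}\cW^0(\xi/\eta)+O(|\xi|^{d+1}),\qquad V^j(\xi)=\eta^d\,\cW^j(\xi/\eta)+O(|\xi|^{d+1}).
\]
The prescribed coefficients are bounded as $\eta\to0$. We may therefore take the $G_\eta$ in a bounded subset of a finite-dimensional space, so that the remainders and their derivatives are controlled uniformly in $\eta$. In the basis $\psi_0,\eta\psi_1,\dots,\eta\psi_N$, the field of $G:=\eta^{1-d}G_\eta$ has coordinates $\cW+O(\eta)$ in $C^1(\cB)$.
\end{proof}

For $n\geq3$ there is already enough freedom at level $k=1$, and no symmetry is needed.

\begin{prop}\label{prop:dipole}
Let $n\geq3$, fix a basis of $E_1$, and let $\cB\subseteq\R^{n-1}$ be a closed ball. The coordinates of the fields $V_G$ on $E_1$, with $G$ smooth, are dense in $C^1(\cB;\R^n)$.
\end{prop}
\begin{proof}
Dilate $y$ so that $\Gamma=e^{-|y|^2/2}$, and identify $e\in\R^n$ with $(e\cdot y)\Gamma\in E_1$. Up to a constant factor,
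\[
V_G(e)=\int_{\R^n}y\,G\big(D^2((e\cdot y)\Gamma)\big)\,dy.
\]
Let $\mathcal C$ be the closure of the linear space of these fields in $C^1(S^{n-1};\R^n)$. For $|e|=1$, write $y=ae+bf$ with $b>0$ and $f$ a unit vector orthogonal to $e$. For $a\neq0$,
\[
D^2((e\cdot y)\Gamma)=-a\Gamma\,(\mathrm{Id}+S),\qquad S=\begin{pmatrix}2-a^2&b(a^{-1}-a)\\b(a^{-1}-a)&-b^2\end{pmatrix}
\]
in the basis $(e,f)$, with $S=0$ on the orthogonal complement. The block has trace $2-a^2-b^2$ and determinant $-b^2/a^2$. So its eigenvalues $s_+>0>s_-$ determine $(|a|,b)$ smoothly. Its eigenvectors are
\[
e_+=e\cos\vartheta+f\sin\vartheta,\qquad e_-=f\cos\vartheta-e\sin\vartheta.
\]
Near $(a,b)=(1,1)$, the angle $\vartheta=\vartheta(a,b)$ is smooth and vanishes exactly when $a=1$.

Let $Q$ be a smooth symmetric two-tensor on $S^{n-1}$, invariant under the antipodal map. Suppose that $M$ is near a positive multiple of some $\mathrm{Id}+S$. Its largest and smallest eigenvalues are then simple. Write them as $\mu(1+s_\pm)$, where $\mu>0$ is the mean of the other $n-2$ eigenvalues, and let $e_\pm$ be their unit eigenvectors. Set
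\[
G(M):=\mu\,\chi(s_+,s_-)\,Q(e_+)[e_-,e_-],
\]
with $\chi$ a bump function. Multiply by a cutoff in the variance of the middle eigenvalues of $M/\mu$, equal to $1$ at $0$. Extend $G$ as an odd function, and by zero elsewhere. This is a smooth operator. Letting $\chi$ concentrate at a point, we see that for $a$ near $1$ the space $\mathcal C$ contains the average over $f$ of
\[
(ae+f)\,Q(e_+)[e_-,e_-].
\]
As $\vartheta$ varies, $e_+$ moves on a geodesic with velocity $e_-$. The average therefore equals
\[
\frac a{n-1}(\trace Q)\,e+\frac{\vartheta}{n^2-1}\big(2\dv Q+\nabla\trace Q\big)+O(\vartheta^2)\quad\mbox{in }C^1.
\]
Taking $a=1$, we find that $\mathcal C$ contains $h(e)e$ for every smooth even function $h$. Subtract the first term, divide by $\vartheta$, and let $a\to1$. The map $Q\mapsto2Q+(\trace Q)\,\mathrm{Id}$ is invertible, so $\mathcal C$ contains the divergence of every smooth symmetric two-tensor on $\R P^{n-1}$.

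On a closed Riemannian manifold, these divergences are exactly the smooth vector fields which are $L^2$-orthogonal to the Killing fields \cite{BE}. The image of $\cB$ in $\R P^{n-1}$ misses an open set, and no nonzero Killing field vanishes on an open set. Hence any smooth tangent field on this image has an extension orthogonal to the Killing fields. Together with the radial fields, this gives all smooth fields over $\cB$.
\end{proof}

\section{Solutions with prescribed asymptotic dynamics}\label{sec:dynamics}

We now combine the two preceding sections. Embed $\cM$ in the interior of a closed ball $\cB\subseteq\R_+^N$, and let $\pi$ be the nearest-point projection onto $\cM$. Choose a smooth vector field $Y$ and a smooth function $b$ on $\cB$ such that, near $\cM$,
\[
Y(\xi)=X(\pi\xi)-L(\xi-\pi\xi),\qquad b(\xi)=c(\pi\xi).
\]
Along orbits of $Y$ near $\cM$, the distance to $\cM$ decays like $e^{-Ls}$. We fix $L$ so large that $\cM$ is a normally hyperbolic attracting manifold. Since $\cV_k$ is only known to be Lipschitz, we need the following form of the persistence theorem.

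\begin{lem}\label{lem:persist}
If $\|\tilde Y-Y\|_{C^{0,1}(\cB)}$ is small enough, there is a Lipschitz map $\iota:\cM\to\cB$ with $\pi\circ\iota=\mathrm{id}$, whose image is invariant under $\tilde Y$ and attracts a fixed neighborhood of $\cM$. As $\tilde Y\to Y$ in $C^{0,1}$, we have $\iota\to\mathrm{id}$ and $(D\pi\,\tilde Y)\circ\iota\to X$ in $C^{0,1}(\cM)$.
\end{lem}
\begin{proof}
For $C^1$ vector fields and $C^1$ norms, this is the theorem of Fenichel \cite{Fenichel} and Hirsch, Pugh and Shub \cite{HPS}. There the attraction is exponential, with constants which are uniform over a $C^1$ neighborhood of $Y$. Near $\cM$, the mollifications of $\tilde Y$ lie in that neighborhood and converge uniformly to $\tilde Y$. Their flows converge to that of $\tilde Y$, and a subsequence of their maps $\iota$ converges uniformly. Invariance, attraction and the Lipschitz bounds pass to the limit.
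\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
First let $n=2$. Apply Proposition \ref{prop:plane} to
\begin{equation}\label{eq:target}
\cW^0:=b,\qquad\cW^j:=Y^j+\xi_jb,
\end{equation}
with a small error, to obtain $k$, $\ell$ and $G$. If we want an isotropic operator, we choose $G$ isotropic and set $G':=G$.

Otherwise we choose $k$ odd. Every $p\in E_k$ is then an odd function, so $|D^2p|$ is even and $\Pi_k|D^2p|=0$. Replacing $G(M)$ by $G(M)-C|M|$ thus leaves $V_G$ unchanged. For $|M|=1$, the Hessian of $G$ at $M$ is bounded and annihilates $M$, while that of $|\cdot|$ is the projection onto $M^\perp$. So for large $C$ the new $G$ is concave. If we want a smooth convex $F$, we set $G':=G$.

For a Bellman operator, let $G'$ be the minimum of the tangent planes of $G$ at the points of a fine, finite, $\Dih_\ell$-invariant net of the unit sphere. These planes are linear, by homogeneity. As the net is refined, the concave functions $G'$ converge to $G$. Their supergradients then converge to $DG$ uniformly on the unit sphere, and so $[G'-G]\to0$.

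In all cases put $F:=-\trace-\ep G'$. Since $F$ is $\Dih_\ell$-invariant, uniqueness in Proposition \ref{prop:eternal} shows that $\cV_k$ commutes with $\Dih_\ell$, and hence preserves $E$. By Lemma \ref{lem:first}, if $\ep$ and $[G'-G]$ are small, the coordinates $\tilde\cW$ of $\ep^{-1}\cV_k$ are close to $\cW$ in $C^{0,1}(\cB)$. For $p=a\,p_\xi$ with $a>0$, the equation $p'=\cV_k(p)$ becomes
\begin{equation}\label{eq:reduced}
a'=\ep\,\tilde\cW^0(\xi)\,a,\qquad\xi'=\ep\,\tilde Y(\xi),\qquad\mbox{where }\tilde Y^j:=\tilde\cW^j-\xi_j\tilde\cW^0.
\end{equation}
By \eqref{eq:target}, $\tilde Y$ is close to $Y$. Take $\iota$ from Lemma \ref{lem:persist} and define
\[
\tilde X:=(D\pi\,\tilde Y)\circ\iota,\quad\tilde c:=\tilde\cW^0\circ\iota,\quad\varphi_z:=U_{p_{\iota(z)}},\quad\alpha:=\frac{n+k}2,\quad\omega:=\ep.
\]
If all the errors are small enough, then $\tilde X$ and $\tilde c$ satisfy the required bound, and $[F+\trace]<\delta$. The map $p\mapsto U_p$ is injective and positively homogeneous, so the normalized functions $\varphi_z/\|\varphi_z\|_\infty$ are distinct. By \eqref{eq:reduced}, the function \eqref{eq:Phi} is $\Phi^p$ for $p=p_{\iota(z(0))}$. Statements (1) and (2) now follow from Theorem \ref{thm:reduction}.

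For $n\geq3$, write $y=(y',y'')\in\R^2\times\R^{n-2}$, and let $M'$ be the upper left $2\times2$ block of $M$. Set $F(M):=-\trace M-\ep G'(M')$, with $\ep$ small enough for Theorem \ref{thm:reduction} to apply in dimension $n$ as well. By homogeneity, $v^p(y',s)\Gamma(y'')$ solves \eqref{eq:level} in $\R^n$. By uniqueness, it is the solution of Proposition \ref{prop:eternal} with parameter $p(y')\Gamma(y'')$. So the theorem holds with the functions $\varphi_z(y')\Gamma(y'')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
Repeat the argument in $\R^n$ with $N=n-1$, $k=1$ and $E=E_1$, using Proposition \ref{prop:dipole} in place of Proposition \ref{prop:plane}. No symmetry of $G'$ is needed now. The argument therefore applies to every $G'$ with $[G'-G]$ small, and so to every $F'$ near $F$.

By Lemma \ref{lem:persist} and \eqref{eq:reduced}, there is a nonempty open cone of $p\in E_1\setminus\{0\}$ for which $\xi(s)$ approaches $\iota(\cM)$. By Remark \ref{rem:zero}, the data in $\Sigma(F')$ whose parameter lies in this cone form a nonempty, relatively open set. For these data $u\sim\Phi^p$, and \eqref{eq:bilip} gives the stated convergence.
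\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:chaos}]
Let $A$ be a hyperbolic automorphism of $\mathbb T^2$, let $\cM$ be its mapping torus, and let $X$ generate the suspension flow, which is Anosov. Choose $c$ equal to $1$ near one periodic orbit and to $-1$ near another. Apply Theorem \ref{thm:main} with $\delta$ small.

The first return map of $\tilde X$ to $\mathbb T^2$ has the form $P=A+e$, where $e$ is small in $C^{0,1}$. For $C^1$ fields this is standard, and the Lipschitz case follows by mollification. We recall the usual proof that $P$ is conjugate to $A$, which needs no more regularity. For $h=\mathrm{id}+\eta$, the equation $P\circ h=h\circ A$ reads
\[
\eta\circ A-A\eta=e\circ(\mathrm{id}+\eta).
\]
The left side is an invertible linear operator on $C(\mathbb T^2;\R^2)$, so the contraction principle gives a small solution $\eta$. The map $h$ is injective because $A$ is expansive, and onto because it is homotopic to the identity. Thus $\tilde X$ is orbit equivalent to $X$. Its periodic orbits give (2), and a dense forward orbit gives (3).

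For (1), let $u\sim\Phi$ with $\Phi$ as in \eqref{eq:Phi}. With $S=\omega\log t$,
\[
-\frac{\log\|u(\cdot,t)\|_\infty}{\log t}=\alpha-\frac\omega S\int_0^S\tilde c(z(s))\,ds+o(1).
\]
For $\theta\in\mathbb T^2$, let $\mathsf T(\theta)$ be the return time of $h(\theta)$, and let $\mathsf C(\theta)$ be the integral of $\tilde c$ up to that time. Both are continuous. If $z(0)=h(\theta)$, the limit points of the time averages of $\tilde c$ are the ratios $\int\mathsf C\,d\nu/\int\mathsf T\,d\nu$, where $\nu$ runs over the limit points of the empirical measures of the $A$-orbit of $\theta$.

The map $A$ has the specification property. By a theorem of Sigmund \cite{Sigmund}, every nonempty, compact, connected set of $A$-invariant probability measures is therefore the set of these limit points for some $\theta$. Along the segment joining the measures on our two periodic orbits, the ratio varies continuously and monotonically, and covers $[-\frac12,\frac12]$. Applying Sigmund's theorem to subsegments, we obtain (1) with $\alpha_1=\alpha-\omega/2$ and $\alpha_2=\alpha+\omega/2$.
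\end{proof}

\begin{remark}
Our planar operators are convex or isotropic, but we have not obtained both properties at once. The proof of convexity needs $k$ to be odd, while the isotropic construction starts from a radial element of $E_k$. In particular, we do not know what happens for the Pucci operators or for Barenblatt's equation $u_t=\Delta u+\ep|\Delta u|$. For the latter, Theorem \ref{thm:reduction} and Lemma \ref{lem:first} lead, when $\ep$ is small and $k$ is even, to the explicit systems $p'=\Pi_k|\Delta p|$ on $E_k$. Does the direction of $p$ converge along all of their orbits?
\end{remark}

\end{document}
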